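\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\done}{\hfill$\square$\medskip}
\newcommand{\fix}{\mathrm{fix}}

\begin{document}
\title{Random greedy regular graphs of high girth are nearly Ramanujan}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G_{n,d,g}$ denote the output of the algorithm of Linial and Simkin, which extends a Hamilton cycle on $n$ vertices to a $d$-regular graph by adding random edges that create no cycle shorter than $g$. Using switchings, we show that if $d\geq 3$ and $c\in(0,1)$ are fixed and $g=\lfloor c\log_{d-1}n\rfloor$, then with probability tending to $1$ every non-trivial eigenvalue of $G_{n,d,g}$ has absolute value at most $2\sqrt{d-1}+o(1)$. This answers a question of Linial and Simkin.
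\end{abstract}

\section{Introduction}

The eigenvalues of random regular graphs are by now well understood. Given a $d$-regular graph $G$ with adjacency eigenvalues $d=\lambda_1\geq\cdots\geq\lambda_n$, let $\lambda(G)=\max_{i\geq2}|\lambda_i|$, and write $q=d-1$. For fixed $d$, the Alon--Boppana bound~\cite{nil} gives $\lambda(G)\geq2\sqrt q-o(1)$. A graph is called Ramanujan if $\lambda(G)\leq 2\sqrt q$, and a sequence of graphs is nearly Ramanujan if $\lambda(G)\leq2\sqrt q+o(1)$. It was shown in~\cite{fri} (see also~\cite{bor}) that a uniformly random $d$-regular graph is nearly Ramanujan asymptotically almost surely (a.a.s.), and in~\cite{hmy} that it is Ramanujan with probability bounded away from $0$.

Less is known if we also ask for large girth. Regular graphs of girth $(1-o(1))\log_qn$ exist for every degree~\cite{es}, and algebraic constructions give Ramanujan graphs of logarithmic girth when $q$ is a prime power~\cite{lps,mar,mor}. In the bipartite case, the girth can be as large as $(\frac32-o(1))\log_qn$ when $q$ is prime~\cite{new}. For arbitrary $d$, nearly Ramanujan graphs of girth $c\log_qn$ were obtained in~\cite{par} for every $c<\frac14$, by removing the short cycles from a random regular graph.

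In this paper, we shall study the following algorithm of Linial and Simkin~\cite{ls}. Let $n$ be even, and start with a Hamilton cycle on $\{1,2,\ldots,n\}$. There are $d-2$ \emph{phases}, each of which adds a perfect matching one edge at a time. A vertex is \emph{unsaturated} if it has not yet received an edge in the current phase. A pair of unsaturated vertices is \emph{close} if their distance in the current graph is at most $g-2$, and \emph{available} otherwise. At \emph{stage} $m$ of a phase, where $m=n,n-2,\ldots,2$ is the number of unsaturated vertices, we add a uniformly random available pair as an edge, or stop if there is none. We say that the process \emph{saturates} if every phase is completed, in which case its output $G_{n,d,g}$ is $d$-regular with girth at least $g$.

It was proved in~\cite{ls} that the process saturates a.a.s.\ if $g\leq c\log_qn$ for a constant $c<1$. The authors asked how far its output resembles a random regular graph, and reported experiments suggesting that it is at least nearly Ramanujan. We shall prove that it is (see Table~\ref{table}). In particular, this gives a polynomial-time algorithm for nearly Ramanujan graphs of every degree, with the constant $\frac14$ of~\cite{par} replaced by $1$. We do not decide whether the output is Ramanujan with probability bounded away from $0$.

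Throughout, $d\geq3$ is fixed, $n$ is even and sufficiently large, and implicit constants depend only on $d$. We write $\ell=\ln n$, and we assume that the integer $g=g(n)$ satisfies
\begin{equation}\label{range}
\frac{h}{\ln\ell}\to\infty,\qquad\textrm{where } h=\min\{g,\ \log_qn-g\}.
\end{equation}
Thus $g\leq2\ell$, and $q^g/n\leq q^{-h}$ is smaller than any fixed negative power of $\ell$.

We shall use the trace method, as introduced for random regular graphs in~\cite{bs} and developed in~\cite{fri,bor}. That method relies on very precise cancellations, and in our setting there is no formula for the probability of containing a given subgraph. We will instead obtain exact cancellations from switchings, after which upper bounds on such probabilities will be enough. (For the use of switchings to study short cycles in the uniform model, see~\cite{mww}.)

In Section~\ref{sat}, we show that close pairs remain rare throughout the process. In Section~\ref{rej}, we describe the process by rejection sampling, and bound the probability that given pairs are accepted or rejected. In Section~\ref{swi}, we use switchings to cancel all walks except those that are accompanied by many short cycles, which we call `witnesses'. These walks are counted in Section~\ref{wit}, and the eigenvalue bound is deduced in Section~\ref{eig}.

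\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{|l|l|}
\hline
Girth parameter & Upper bound on $\lambda(G_{n,d,g})$, a.a.s.\\
\hline
$g=\lfloor c\log_qn\rfloor$, with $0<c<1$ & $2\sqrt q+O\big((\ln\ln n/(\min\{c,1-c\}\ln n))^2\big)$\\
$g=\lfloor\log_qn-(\ln\ln n)^2\rfloor$ & $2\sqrt q+O\big((\ln\ln n)^{-2}\big)$\\
any $g$ satisfying (\ref{range}) & $2\sqrt q+O\big((\ln\ln n/h)^2\big)$\\
\hline
\end{tabular}
\caption{The bounds given by Theorem~\ref{main}.}\label{table}
\end{table}

\section{Saturation}\label{sat}

We begin by showing that every unsaturated vertex has almost all of its possible partners available until very near the end of each phase. We shall need the failure probability to be much smaller than any negative power of $n$.

\begin{Definition}
Let $\eta=\ell^{-6}$ and $m_0=2\lceil\ell^{20}\rceil$. Stage $m$ of a phase is \emph{bad} if $m>m_0$ and some unsaturated vertex belongs to more than $\eta m$ close pairs. Otherwise, it is \emph{good}.
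\end{Definition}

Let $a_m$ denote the number of available pairs at stage $m$. At a good stage $m>m_0$, we have
\begin{equation}\label{avail}
(1-2\eta)\frac{m^2}{2}\leq a_m\leq\frac{m^2}{2}.
\end{equation}
Our first lemma follows a calculation made in Section 2 of~\cite{ls} for the early part of a phase.

\begin{Lemma}\label{early}
Fix a phase, condition on the graph at its start, and let $m^*\in[m_0,n]$ be even. Let $F$ be a set of disjoint pairs, each $e\in F$ having a prescribed stage $m(e)>m^*$, and let $U$ be a set of further vertices, with $2|F|+|U|\leq\ell^4$. Then the probability that all stages $m>m^*$ are good, each $e\in F$ is added at stage $m(e)$, and all of $U$ is unsaturated at stage $m^*$ is at most
\[
2\left(\frac{2}{n^2}\right)^{|F|}\left(\frac{m^*}{n}\right)^{|U|}.
\]
\end{Lemma}
\textbf{Proof}
We may assume that the stages $m(e)$ are distinct. Give both ends of each $e\in F$ the `deadline' $m(e)$, and give each vertex of $U$ the deadline $m^*$. Let $y_m$ be the number of these vertices with deadline less than $m$. They must all be missed at stage $m$, and we have $y_m\leq\ell^4\leq\eta m$.

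Suppose that stage $m>m^*$ is good and that our requirements have been met so far. At least $y_m(m-y_m-\eta m)\geq(1-2\eta)y_mm$ available pairs contain one of the $y_m$ vertices. By (\ref{avail}), the conditional probability of missing them is therefore at most
\[
b_m:=\exp\left(-(1-2\eta)\frac{2y_m}{m}\right).
\]
If $m=m(e)$, then the conditional probability of choosing $e$ is at most $1/a_m\leq(2/m^2)\exp(5\eta)b_m$, since $b_m\geq\exp(-2\eta)$.

We now multiply these bounds over all stages $m>m^*$. The sum of $2/m$ over the stages $m>m'$ is at least $\ln(n/(m'+2))$, and so a vertex with deadline $m'$ contributes a factor of at most $(m'/n)\exp(3\eta\ell)$ to $\prod b_m$. Each $e\in F$ thus contributes $(2/m(e)^2)(m(e)/n)^2=2/n^2$ and each vertex of $U$ contributes $m^*/n$, up to a total error factor of at most $\exp(5\eta\ell^4+3\eta\ell^5)\leq2$.
\done

We may now use Lemma~\ref{early} to show that there is unlikely to be a first bad stage. For $g\leq c\log_qn$, part (b) below is the main theorem of~\cite{ls}, and the last step of its proof is taken from there.

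\begin{Theorem}\label{good}
(a) The probability that the process reaches a bad stage is at most $\exp(-\ell^2)$.\\
(b) The process saturates a.a.s.
\end{Theorem}
\textbf{Proof}
(a) Fix a phase, the graph at its start, a stage $m>m_0$ and a vertex $v$. Call the edges of the starting graph `old', and those of the current phase `new'. If all earlier stages of the phase are good, let $X$ be the number of unsaturated vertices other than $v$ within distance $g-2$ of $v$ at stage $m$. Otherwise, let $X=0$. Let $j=\lceil\ell^2\rceil$.

Given an ordered $j$-tuple of distinct vertices counted by $X$, take the union of their paths to $v$ in a breadth-first search tree. This union can be built from $v$ by adding $j$ edge-disjoint paths, of lengths between $0$ and $g-2$, each starting at a vertex already present and ending at the next vertex of the tuple.

There are at most $jg$ choices for the start of such a path. At each step, we either name an old edge or declare that the edge is new. The old graph has degree at most $d-1$ and the new edges form a matching, so there are at most $d$ options for the first step and at most $q$ for each later one. This gives at most $1+\sum_{i=1}^{g-2}dq^{i-1}\leq q^g$ descriptions of the path. For each new edge, we also have at most $n$ choices for its far end and $n/2$ for its stage, and these are cancelled by the factor $2/n^2$ in Lemma~\ref{early}. Applying that lemma with $m^*=m$ and with $U$ equal to our tuple, we obtain
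\[
\mathbf{E}[X(X-1)\cdots(X-j+1)]\leq2\left(\frac{jgq^gm}{n}\right)^j\leq2\left(\frac{\eta m}{20}\right)^j.
\]
Since $\eta m\geq2j$, it follows that $\mathbf{P}[X>\eta m]\leq2\cdot10^{-j}$. Summing over the fewer than $dn^2$ choices of phase, stage and vertex gives (a).

(b) A phase with no bad stage must reach stage $m_0$. By the same path count, the probability that it does so and then has a close pair is at most $2nq^g(m_0/n)^2\leq2m_0^2q^{-h}$, which tends to $0$.

Suppose instead that there is no close pair at stage $m_0$, and let $W$ be the set of vertices unsaturated at that stage. If a close pair appeared later in the phase, we could follow a shortest path from one of its vertices until we next met $W$. This part of the path would contain no edge added at stage $m_0$ or later, and so there would have been a close pair at stage $m_0$ after all. Hence the phase is completed.
\done

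\section{Rejections}\label{rej}

The probability of a given run of the process involves all the numbers $a_m$, and these change when edges are switched. In this section, we shall remove this difficulty by recording some extra information.

From now on, the initial cycle is chosen uniformly from the $(n-1)!$ directed Hamilton cycles, which only relabels the output. At each stage, we make \emph{trials}, each being a uniformly random pair of unsaturated vertices. Close pairs are rejected, and the first available pair is accepted. This does not change the distribution of the edges added.

\begin{Definition}
A \emph{history} $H$ consists of a directed Hamilton cycle and, for each phase, a finite sequence of trials marked `accepted' or `rejected'. We require that no trial meets an earlier accepted trial of the same phase, and that the accepted trials of each phase form a perfect matching.

The \emph{weight} of $H$ is $\frac{1}{(n-1)!}\prod\binom{m}{2}^{-1}$, where the product is over all trials and $m$ is the number of unsaturated vertices when the trial is made. We call $H$ \emph{valid} if the rejected trials are exactly those that are close when they are made.
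\end{Definition}

The valid histories are precisely the saturating runs, and the probability of each is its weight. Crucially, if we apply a permutation of the vertices to all the trials of one phase, then we obtain another history of the same weight (although not necessarily a valid one).

We shall regard each Hamilton edge as labelled with its direction, and each other pair as labelled with its phase. Given a set $F$ of labelled edges, we say that a set $R'$ of labelled pairs is a \emph{forest on} $F$ if each pair in $R'$ links two different members of $F$ from its own phase, and these links form a forest with vertex set $F$.

\begin{Lemma}\label{spread}
Let $F$ be a set of at most $\ell^3$ labelled edges, and let $R'$ be a forest on $F$. Then the probability that the process saturates with no bad stage, that its output contains $F$, and that every pair in $R'$ is rejected at least once in its phase is at most
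\[
4^d\,n^{-|F|}\left(\frac{\ell^{70}}{n}\right)^{|R'|}.
\]
\end{Lemma}
\textbf{Proof}
A given set of $i\leq\ell^3$ directed edges lies in the initial cycle with probability at most $(n-1-i)!/(n-1)!\leq2n^{-i}$. It therefore suffices to treat a single phase, conditioned on everything before it, and to obtain the stated bound with $4$ in place of $4^d$. So let $F$ and $R'$ belong to one phase, where we may assume that $F$ is a matching. By rooting each tree of the forest, we assign to each pair in $R'$ one of the two edges that it links, called its `child', with different pairs having different children.

Condition on the sequence of accepted pairs, and suppose that it completes the phase, contains $F$ and has no bad stage. The rejections at different stages are then independent. At stage $m$, any $i$ given close pairs are all tried before the first available pair with probability $\binom{a_m+i}{i}^{-1}\leq i!\,a_m^{-i}$. A pair cannot be tried after its child has been accepted. Summing over the ways to assign stages to the pairs in $R'$, we see that they are all rejected with conditional probability at most
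\[
|R'|!\prod_{\textrm{children }e}\ \sum_{m\geq m(e)}\frac{1}{a_m},
\]
where $m(e)$ is the stage at which $e$ is accepted. By (\ref{avail}), the inner sum is at most $3/m(e)$ if $m(e)>m_0$. Since $a_m\geq1$, it is at most $m_0$ in any case.

For each $e\in F$, we now either prescribe a stage $m(e)>m_0$ or require that both its ends are unsaturated at stage $m_0$, and we apply Lemma~\ref{early} with $m^*=m_0$. After summing over these options, an edge that is not a child contributes a factor of at most
\[
\frac n2\cdot\frac{2}{n^2}+\frac{m_0^2}{n^2}=\frac1n\left(1+\frac{m_0^2}{n}\right),
\]
while a child contributes at most
\[
\sum_{m>m_0}\frac{2}{n^2}\cdot\frac3m+\frac{m_0^3}{n^2}\leq\frac{2m_0^3}{n^2}.
\]
The result follows, since $(1+m_0^2/n)^{|F|}\leq2$, $|R'|!\leq\ell^{3|R'|}$ and $2m_0^3\ell^3\leq\ell^{70}$.
\done

\section{Switchings}\label{swi}

We now turn to closed walks. Let
\[
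L=\lfloor h/64\rfloor,\qquad k=2\lceil\ell\rceil,\qquad K=kL.
\]
A history defines $d$ permutations $\sigma_a$ of the vertices, indexed by the \emph{letters} $a\in\{+,-,1,\ldots,d-2\}$. Here $\sigma_+$ and $\sigma_-$ move forwards and backwards along the Hamilton cycle, and $\sigma_r$ exchanges the ends of each edge accepted in phase $r$. The letters $+$ and $-$ are inverse to each other, and each \emph{matching letter} $r$ is its own inverse.

Let $\mathcal W$ be the set of words $w=w_1\cdots w_K$ that contain a matching letter and are cyclically reduced (that is, $w_{i+1}$ is never the inverse of $w_i$, with indices taken modulo $K$). Let $\fix(w)$ be the number of vertices that return to themselves when $\sigma_{w_1},\ldots,\sigma_{w_K}$ are applied in turn. Our aim is to bound the expectation of
\[
\Phi=\sum_{w\in\mathcal W}(\fix(w)-1),
\]
where we set $\Phi=0$ if the process does not saturate.

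\begin{Definition}
Divide $w\in\mathcal W$ into $k$ consecutive \emph{blocks} of length $L$, and call a block \emph{plain} if it has no matching letter. In every other block, the position of the first matching letter is called a \emph{mark}. Let $T=T(w)$ be the set of marks.

A \emph{route} $\gamma$ consists of a word $w\in\mathcal W$, vertices $v_1,\ldots,v_K$, and a vertex $x_t$ for each $t\in T$. We put $v_0=v_K$. Given $S\subseteq T$, a history \emph{follows} $(\gamma,S)$ if
\[
\sigma_{w_i}(v_{i-1})=v_i\ \textrm{ for all }i\notin S,\qquad\sigma_{w_t}(v_{t-1})=x_t\ \textrm{ for all }t\in S.
\]
\end{Definition}

As in~\cite{bor}, we shall work with centred matrices, but we centre only at the marks. Let $P_a$ be the matrix with entries $\mathbf 1[\sigma_a(u)=v]$, and let $\Pi$ be the orthogonal projection onto the vectors with sum zero. Then $\fix(w)-1=\mathrm{tr}(P_{w_1}\cdots P_{w_K}\Pi)$. Since $\Pi^2=\Pi$ commutes with every $P_a$ and $T\neq\emptyset$, we may instead place a copy of $\Pi$ after each marked letter. The entries of $P_a\Pi$ are
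\[
\mathbf 1[\sigma_a(u)=v]-\frac1n=\frac1n\sum_{x}\big(\mathbf 1[\sigma_a(u)=v]-\mathbf 1[\sigma_a(u)=x]\big).
\]
Hence, if the process saturates with history $H$, we have
\begin{equation}\label{expand}
\Phi=\sum_\gamma n^{-|T|}\sum_{S\subseteq T}(-1)^{|S|}\,\mathbf 1[H\textrm{ follows }(\gamma,S)].
\end{equation}

\begin{Definition}
A mark $t$ of a route $\gamma$ is \emph{free} if each of $v_t$ and $x_t$ occurs only once in the list $v_1,\ldots,v_K,(x_s)_{s\in T}$. For every mark $t$, we introduce a \emph{virtual edge} $f_t$ joining $v_t$ to $x_t$ (a loop if $v_t=x_t$).

The \emph{edges of a history} $H$ are its Hamilton edges and all of its trials. A \emph{witness} for a mark $t$ is a cycle, made of edges of $H$ and virtual edges, that passes through $v_t$ or $x_t$ and contains fewer than $g$ edges of $H$, at most one of which is rejected.
\end{Definition}

Here and below, two parallel edges count as a cycle.

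\begin{Lemma}\label{cancel}
Let $\mathcal B(\gamma,S)$ be the event that the process saturates, its history follows $(\gamma,S)$, and every free mark has a witness. Then
\[
|\mathbf{E}[\Phi]|\leq\sum_\gamma n^{-|T|}\sum_{S\subseteq T}\mathbf{P}[\mathcal B(\gamma,S)].
\]
\end{Lemma}
\textbf{Sketch of Proof}
Exchanging $v_t$ and $x_t$ throughout phase $w_t$ changes the sign of a term in (\ref{expand}) without changing its weight. The two terms cancel unless the exchange affects validity, and this can only happen because of a short cycle at $v_t$ or $x_t$. We perform these exchanges at all the free marks together.
\medskip

\noindent\textbf{Full Proof}
Fix $\gamma$, and let $I$ be its set of free marks. For $t\in I$, let $\tau_tH$ be obtained from a history $H$ by applying the transposition $(v_t\ x_t)$ to every trial of phase $w_t$.

We claim that if $H$ follows $(\gamma,S)$, then $\tau_tH$ follows $(\gamma,S\triangle\{t\})$. Only the permutation $\sigma_{w_t}$ is altered. Since $t$ is free, the only conditions that mention $v_t$ or $x_t$ are those for $i=t$ and $i=t+1$. The second is unaffected, as $w_{t+1}\neq w_t$. In the first, $v_{t-1}$ is fixed by the transposition and its image is switched between $v_t$ and $x_t$. This proves the claim.

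The maps $(S,H)\mapsto(S\triangle\{t\},\tau_tH)$ are commuting involutions on the set of pairs $(S,H)$ in which $H$, valid or not, follows $(\gamma,S)$. They divide this set into finite orbits, on each of which the weight is constant. By (\ref{expand}), the contribution of an orbit to $\mathbf{E}[\Phi]$ is $n^{-|T|}$ times this weight times $\sum(-1)^{|S|}\mathbf 1[H\textrm{ is valid}]$. It suffices to show that, if this sum is non-zero, then in every member of the orbit every $t\in I$ has a witness.

Call a cycle formed by edges of a history \emph{short} if it has fewer than $g$ edges, at most one of which is rejected. A trial is close exactly when it lies in a short cycle whose other edges are Hamilton edges or earlier accepted trials. Thus, given the order and the marking of the trials, validity depends only on which sets of Hamilton edges and trials form short cycles.

Fix $t\in I$, and call a trial `affected' if it belongs to phase $w_t$ and meets $\{v_t,x_t\}$. The same trials are affected in all members of the orbit, and $\tau_t$ moves no other edge. If no member had a short cycle containing an affected trial, then $\tau_t$ would preserve validity throughout the orbit, and our sum would be zero. So, given any member $(S,H)$, there is a set $A\subseteq I$ such that $(\prod_{s\in A}\tau_s)H$ has a short cycle $C$ containing an affected trial.

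Now consider the corresponding edges in $H$ itself. They are obtained from $C$ by moving some ends of edges between $v_s$ and $x_s$, for $s\in A$, and each such move changes the parity of the degrees at just these two vertices. Adding $f_s$ whenever an odd number of ends are moved, we obtain a graph with all degrees even. This splits into edge-disjoint cycles, and the one containing the affected trial is a witness for $t$.
\done

\section{Witnesses}\label{wit}

We shall now bound the sum in Lemma~\ref{cancel}. To do this, we collect the walk and its witnesses into a single graph to which Lemma~\ref{spread} applies.

Suppose that $\mathcal B(\gamma,S)$ holds, and choose a witness $Z_t$ for each free mark $t$. We refer to the edges of the output graph as \emph{real}. The \emph{tour} is the closed walk whose $i$th step takes the real edge from $v_{i-1}$ to $\sigma_{w_i}(v_{i-1})$ and then, if $i\in S$, the virtual edge $f_i$. Since $w$ is cyclically reduced and the output is simple, consecutive edges of the tour are always distinct.

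Let $R$ be the set of labelled rejected pairs in the chosen witnesses. The \emph{anchors} of a pair in $R$ are the real edges of the same phase at its two ends. These are distinct, since a close pair can never become available. View $R$ as a multigraph whose vertices are the anchors, and let $R'\subseteq R$ be a maximal forest in it. Note that $|R'|\leq k$, and that there are at most $2|R'|$ anchors.

\begin{Definition}
The \emph{support} $\Gamma$ is the labelled multigraph formed by the real edges of the tour and of the chosen witnesses, the anchors, all the virtual edges, and the pairs in $R'$. We write $\beta=|E(\Gamma)|-|V(\Gamma)|+1$.
\end{Definition}

The ends of any pair in $R\setminus R'$ are joined by a path made of anchors and pairs in $R'$. It follows that $\Gamma$ is connected, and so $\beta$ is the dimension of its cycle space over $\mathbb F_2$.

\begin{Lemma}\label{edges}
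At most $K/2+(g+32L)\beta$ real edges of $\Gamma$ are not traversed by any plain block.
\end{Lemma}
\textbf{Sketch of Proof}
There are at most $\beta$ independent witnesses, each with fewer than $g$ real edges, and at most $K/2$ real edges are traversed more than once. Any other edge that we need to count lies in a block with a mark. If the graph did not branch along this block, then the mark would be free but would have no witness. Hence there are only $O(\beta)$ such blocks.
\medskip

\noindent\textbf{Full Proof}
For each pair in $R'$, take a chosen witness containing it. These cycles lie in $\Gamma$ and are linearly independent, since each contains just one rejected pair. Hence $|R'|\leq\beta$, and there are at most $2\beta$ anchors.

If a witness $Z_t$ contains a pair in $R\setminus R'$, replace that pair (working modulo $2$) by a path of anchors and pairs in $R'$. In this way, every $Z_t$ gives an element $Z_t'$ of the cycle space of $\Gamma$ that has the same real edges as $Z_t$, apart from anchors. At most $\beta$ of the $Z_t'$ span all of them, and so contain every edge that occurs in any of them. Thus,
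\begin{equation}\label{witnessedges}
\textrm{at most $(g+2)\beta$ real edges are anchors or lie in a chosen witness.}
\end{equation}

Call a block \emph{exceptional} if it is not plain and contains a real edge that is traversed just once by the tour and lies in no chosen witness. At most $K/2$ real edges are traversed more than once. By (\ref{witnessedges}), it therefore suffices to show that there are at most $30\beta$ exceptional blocks.

Consider the union of the tour, the chosen witnesses and all the virtual edges. The only possible vertices of degree $1$ in this union are among the $x_t$. Delete these, and call the resulting graph $\Delta$. It has minimum degree at least $2$, and it contains the tour and the chosen witnesses. Let $\Delta'\subseteq\Gamma$ be obtained from $\Delta$ by deleting the edges in $R\setminus R'$, and let $Y$ be the set of vertices of $\Delta'$ that have degree at least $3$ in $\Delta'$ or are ends of anchors. Every other vertex has degree exactly $2$ in both $\Delta$ and $\Delta'$, and so
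\[
\sum_{y\in Y}(\deg_{\Delta'}y-2)=2\big(|E(\Delta')|-|V(\Delta')|\big)\leq2\beta.
\]
We have $\deg y\leq3(\deg y-2)$ when $\deg y\geq3$, and $\deg y\leq3(\deg y-2)+6$ for the at most $4\beta$ ends of anchors. Hence at most $30\beta$ edges of $\Delta'$ meet $Y$.

At a vertex of $\Delta$ outside $Y$, the two edges are traversed equally often by the tour, and a chosen witness contains both of them or neither. We claim that every exceptional block visits $Y$. If one does not, then each of its vertices is visited just once by the tour and lies on no chosen witness. Let $t$ be its mark.
\medskip

\noindent Case (a): if $t\notin S$\\
Both edges of $\Delta$ at $v_t$ are real. Thus $f_t$ is not in $\Delta$, and so $x_t$ was deleted as a vertex of degree $1$. This means that $x_t$ lies on neither the tour nor a chosen witness, and differs from every other $x_s$. Also, $v_t$ is not equal to any $x_s$, since $f_s$ would then be a third edge of $\Delta$ at $v_t$.
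\medskip

\noindent Case (b): if $t\in S$\\
The block visits both $x_t$ and $v_t$, and at each of them the edges of $\Delta$ are $f_t$ and one real edge. Neither vertex is equal to $x_s$ for any $s\neq t$, since $f_s$ would again be a third edge.
\medskip

In both cases, $t$ is free and no chosen witness passes through $v_t$ or $x_t$. This contradicts the choice of $Z_t$, and proves the claim.

Finally, in an exceptional block, start from an edge that is traversed just once and move along the block towards a vertex of $Y$, stopping at the first one reached. All the edges passed are traversed just once. So the block contains an edge of $\Delta'$ that meets $Y$ and belongs to no other block. Hence there are at most $30\beta$ exceptional blocks.
\done

We can now obtain our main estimate:

\begin{Theorem}\label{moment}
We have $|\mathbf{E}[\Phi]|\leq n\,q^{K/2}\,\ell^{O(k)}$.
\end{Theorem}
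\textbf{Proof}
We use Lemma~\ref{cancel}, dealing first with the runs that have a bad stage. Given a history, $w$ and $S$, it follows $(\gamma,S)$ for at most $n^{1+|T|}$ routes $\gamma$ with word $w$, since we may choose only $v_0$ and one of $v_t,x_t$ for each mark. Since $h\leq\frac12\log_qn$, we have $q^K\leq\exp(\ell^2/32)$. By Theorem~\ref{good}(a), these runs therefore contribute at most $\exp(-\ell^2)\cdot dq^{K-1}2^kn\leq1$.

For the remaining runs, we take a union bound over the triples $(\gamma,S,\Gamma)$ that can arise. If $\Gamma$ has $\rho$ real edges, then $\rho\leq K+kg+2k\leq\ell^3$, and $R'$ is a forest on these edges. By Lemma~\ref{spread}, the triple contributes at most
\begin{equation}\label{cost}
4^d\,\ell^{70k}\,n^{-\rho-|T|-|R'|}.
\end{equation}

It remains to count the triples with a given value of $\beta$. Call a vertex of $\Gamma$ a \emph{node} if it is one of $v_L,v_{2L},\ldots,v_K$, or is $v_t$ or $x_t$ for a mark $t$, or is an end of an anchor, or has degree at least $3$. Every vertex of degree $1$ is an $x_t$ or an end of an anchor, so there are at most $5k$ of these, and hence at most $2\beta+5k$ vertices of degree at least $3$. The number $\nu$ of nodes is thus $O(k+\beta)$. Every other vertex has exactly two edges, both real. The real edges therefore split into \emph{threads}, which are paths (possibly closed) between nodes with no nodes in their interiors. If there are $p$ threads, then
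\begin{equation}\label{euler}
\beta=p+|T|+|R'|-\nu+1,
\end{equation}
and in particular $p=O(k+\beta)$. Since blocks begin and end at nodes, a plain block that uses an edge of a thread traverses the whole thread. We then call the thread plain as well.

We shall describe a triple by giving the following information:
\begin{enumerate}
\item[(i)] The numbers $\nu$, $p$ and $|R'|$, the sets $T$ and $S$, and a list of the nodes.
\item[(ii)] The positions in this list of the vertices $v_{jL}$, $v_t$ and $x_t$; the ends and the phase of each pair in $R'$; and, for each thread, its ends, its length and whether it is plain.
\item[(iii)] The interior vertices of the threads.
\item[(iv)] The word read along each thread.
\end{enumerate}
There are at most $n^\nu$ choices for the list of nodes. The rest of (i) and (ii) consists of $O(k+\beta)$ choices with $\ell^{O(1)}$ options each. There are at most $n^{\rho-p}$ choices for (iii). In (iv), a plain thread has two possible words, and any other thread of length $j$ has at most $dq^{j-1}\leq2q^j$. By Lemma~\ref{edges}, this gives at most $2^pq^{K/2+(g+32L)\beta}$ choices.

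This information clearly determines $S$ and $\Gamma$. It also determines $\gamma$. Indeed, the vertices named in (ii) cut the real part of the tour into non-backtracking walks of length at most $L$ with known ends. Each such walk is unique, because the real edges form a graph of girth at least $g>2L$, and its letters can be read from the labels in $\Gamma$.

When we multiply by (\ref{cost}), the exponent of $n$ becomes $\nu-p-|T|-|R'|$, which is $1-\beta$ by (\ref{euler}). Hence, for some constant $C$, we have
\[
|\mathbf{E}[\Phi]|\leq1+n\,q^{K/2}\,\ell^{Ck}\sum_{\beta\geq0}\left(\frac{\ell^{C}q^{g+32L}}{n}\right)^{\beta}.
\]
Since $32L\leq h/2$, the ratio of this series is at most $\ell^Cq^{-h/2}$, which tends to $0$ by (\ref{range}).
\done

\section{Eigenvalues}\label{eig}

To pass from closed walks to eigenvalues, we shall use the following standard consequence of the Ihara--Bass formula:

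\begin{Proposition}[see~\cite{bass}]\label{ihara}
Let $G$ be a simple $d$-regular graph with eigenvalues $\lambda_1,\ldots,\lambda_n$, and let $\mu_i$ and $\mu_i'$ be the roots of $z^2-\lambda_iz+q$. Let $N_K$ be the number of rooted, directed, closed walks of length $K$ in $G$ that never backtrack, including between their last and first steps. Then
\[
N_K=\sum_{i=1}^n\big(\mu_i^K+(\mu_i')^K\big)+\frac{(d-2)n}{2}\big(1+(-1)^K\big).
\]
\end{Proposition}

Together with Theorems~\ref{good} and~\ref{moment}, this gives our main result:

\begin{Theorem}\label{main}
For every $d\geq3$, there is a constant $C(d)$ with the following property. Let $n$ tend to infinity through even values, and let $g(n)$ be an integer-valued function for which $h=\min\{g,\ \log_{d-1}n-g\}$ satisfies $h/\ln\ln n\to\infty$. Then a.a.s.\ the process saturates and
\[
\lambda(G_{n,d,g})\leq2\sqrt{d-1}+C(d)\left(\frac{\ln\ln n}{h}\right)^2.
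\]
\end{Theorem}
\textbf{Proof}
Let $\mathcal S$ be the event that the process saturates, so that $\mathbf{P}[\mathcal S]\to1$ by Theorem~\ref{good}(b). On $\mathcal S$, the number $N_K$ is the sum of $\fix(w)$ over all cyclically reduced words of length $K$. The number of these words is $\mathrm{tr}(Q^K)$, where $Q$ is the $d\times d$ matrix with $Q_{ab}=0$ if $b$ is the inverse of $a$ and $Q_{ab}=1$ otherwise. This matrix has one eigenvalue $q$, and all its others are $\pm1$. The only two such words outside $\mathcal W$ run along the Hamilton cycle, and they have no fixed points since $K<n$. Hence
\begin{equation}\label{compare}
|N_K-q^K-\Phi|\leq d+1.
\end{equation}

Define $\theta\geq0$ by $\max\{\lambda(G_{n,d,g}),2\sqrt q\}=2\sqrt q\cosh\theta$, and recall that $K$ is even. In Proposition~\ref{ihara}, the eigenvalue $\lambda_1=d$ contributes $q^K+1$. An eigenvalue in $[-2\sqrt q,2\sqrt q]$ contributes at least $-2q^{K/2}$, while an eigenvalue $\pm2\sqrt q\cosh\phi$ contributes $2q^{K/2}\cosh(K\phi)$. It follows that
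\[
N_K-q^K+2nq^{K/2}\geq q^{K/2}\exp(K\theta).
\]
By (\ref{compare}) and Theorem~\ref{moment}, there is therefore a constant $C_1$ such that
\[
\mathbf{E}[\exp(K\theta)\mathbf 1_{\mathcal S}]\leq n\,\ell^{C_1k}.
\]
Since $K=kL$, Markov's inequality gives
\[
\mathbf{P}\left[\mathcal S\textrm{ holds and }\theta>\frac{(C_1+1)\ln\ell}{L}\right]\leq n\,\ell^{-k}\to0.
\]
Thus, a.a.s.\ we have $\theta=O(\ln\ell/h)=o(1)$, and the result follows from the fact that $\cosh\theta\leq1+\theta^2$ for $0\leq\theta\leq1$.
\done

\end{document}
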